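\documentclass[11pt]{llncs}

\usepackage{amsmath,amssymb}

\allowdisplaybreaks
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathrm{E}}
\def\eps{\varepsilon}

\begin{document}

\title{Asymptotically Perfect Covering Codes\\ over Arbitrary Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We prove that, for every alphabet size $q$, there are $q$-ary codes of
covering radius one whose density tends to $1$ as the length grows.
Kabatyanskii and Panchenko showed this in 1988 for prime powers, and the
other alphabets have remained open.
For larger radii $R$, we reduce arbitrary alphabets to large prime ones,
and lower the density bound from $O(R\ln R)$ to $R\ln\ln R+O(R)$ for
every $q$.
\end{abstract}

\section{Introduction}

How many Hamming balls of radius $R$ are needed to cover all words of
length $n$ over an alphabet of size $q$?
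This number, denoted by $K_q(n,R)$, is the basic quantity in the theory of
covering codes~\cite{CHLL97}.
A ball contains $V_q(n,R)=\sum_{i\leq R}\binom{n}{i}(q-1)^i$ words, so the
optimal \emph{density}
\[
 \mu_q(n,R)=K_q(n,R)\,V_q(n,R)/q^n
\]
is at least $1$, with equality exactly when a perfect code exists.
Let $\mu^*_q(R)=\limsup_{n\to\infty}\mu_q(n,R)$.
A long-standing conjecture says that $\mu^*_q(R)=1$ for all $q$ and $R$;
see~\cite{CHLL97,KSV03}.

Kabatyanskii and Panchenko~\cite{KP88} proved that $\mu^*_q(1)=1$ when $q$
is a prime power.
For $q=R=2$, Struik~\cite{Str94} obtained density tending to $1$ along a
sequence of lengths.
Linear codes of small radius have been improved repeatedly,
see~\cite{Dav90,DGMP09,DMPW26} for example.
For general $q$ and $R$, Krivelevich, Sudakov and Vu~\cite{KSV03} showed
that $\mu^*_q(R)=O(R\ln R)$, and we know of no published bound of smaller
order.

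The constructions of density close to $1$ all rest on finite fields.
When $q$ is not a prime power, no nontrivial perfect code is known, and the
conjecture is open already for radius one.
One can merge symbols until their number is a prime power $q'<q$, and then
apply~\cite{KP88}.
This gives $\mu^*_q(1)\leq(q-1)/(q'-1)$, which is $5/4$ for $q=6$.
Is a loss of this kind unavoidable?

\subsection*{Our Contribution}

We show that it is not, which settles the conjecture for radius one.

\begin{theorem}\label{theo:main}
For every integer $q\geq 2$, we have $\lim_{n\to\infty}\mu_q(n,1)=1$.
That is, $K_q(n,1)=(1+o(1))\,q^n/((q-1)n)$.
\end{theorem}

We do not settle the conjecture for $R\geq 2$.
There we obtain the following two results.

\begin{theorem}\label{theo:transfer}
For all integers $q,a\geq 2$ and $R\geq 1$, we have
$\mu^*_q(R)\leq(a/(a-1))^R\mu^*_a(R)$.
In particular, if $\mu^*_a(R)=1$ for infinitely many primes $a$, then
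$\mu^*_q(R)=1$ for every $q$.
\end{theorem}

\begin{theorem}\label{theo:loglog}
There is an absolute constant $R_0$ such that
$\mu^*_q(R)\leq R\ln\ln R+12R$ for all $R\geq R_0$ and all $q\geq 2$.
\end{theorem}

We describe our codes using a notion of Makino, Tamaki and
Yamamoto~\cite{MTY11}, who used it to derandomize a 3-SAT algorithm.
They let the radius vary from codeword to codeword, and concatenate the
resulting \emph{$[\ell]$-covering codes} so that the radii add up.
Our codes, too, are first built with non-uniform radii on most of the
coordinates, and the remaining coordinates spend the radius that is left.
For Theorems~\ref{theo:main} and~\ref{theo:transfer} the radii $0$ and $R$
are enough, as in~\cite{CEK02,KSV03}.
The gain in Theorem~\ref{theo:loglog} comes from using a whole range of
radii.

The main work is to find the words of radius one without a field.
Consider the alphabet $\Z_2\times\Z_3$.
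Changing a symbol may alter its binary part, its ternary part, or both.
It is not hard to couple a binary syndrome with a ternary one so that
changes of the first two kinds reach nearly every value.
A change of the third kind moves both syndromes in unrelated ways, and one
should then expect a constant fraction of the values to be missed.
We avoid this by writing the position of the change as a cyclic sequence
of digits, arranged so that each parity check determines one digit from the
preceding ones.
The required position is then a fixed point of a long composition of maps.
We make these maps coalesce, so that the composition is constant and
therefore has a fixed point.
This is the principle behind coupling from the past~\cite{PW96}.
Each map loses a little efficiency, so coalescence must be fast.
We achieve this with syndromes that imitate addition modulo a large prime
$M$ with loss $M^{-\Omega(1)}$, and whose changes can be predicted with
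probability $M^{-o(1)}$.

Two further ingredients are borrowed.
Reading Hamming syndromes as symbols over another prime field goes back
to~\cite{KP88}.
Lemma~\ref{lemm:lift} is a nonlinear form of Davydov's concatenating
construction~\cite{Dav90}; see also Blokhuis and Lam~\cite{BL84}.

\section{Preliminaries}

Fix $q\geq 2$ and write $q=p_1p_2\cdots p_k$, where the $p_j$ are primes,
not necessarily distinct.
We identify the alphabet with the group
$G=\Z_{p_1}\times\cdots\times\Z_{p_k}$.
The Hamming distance is denoted by $d(x,y)$, and $x+ge_i$ is the word
obtained from $x$ by adding $g$ at position $i$.
Unless stated otherwise, random choices are uniform and independent, and
implied constants may depend on $q$ and $R$.
We use two known results.

\begin{lemma}[greedy covering, Lov\'asz \cite{Lov75}]\label{lemm:greedy}
For all $q,n,R$, we have $\mu_q(n,R)\leq 1+\ln V_q(n,R)$.
\end{lemma}

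\begin{lemma}[Baker, Harman and Pintz \cite{BHP01}]\label{lemm:primes}
For every sufficiently large real $x$, the interval $[x-x^{0.525},x]$
contains a prime.
\end{lemma}

\begin{definition}[\cite{MTY11}]
\rm
Codes $C(0),\dots,C(R)\subset G^n$ form an \emph{$[R]$-covering code} if
every word is within distance $r$ of a word of $C(r)$, for some
$0\leq r\leq R$.
\end{definition}

The next lemma turns such codes into ordinary ones.

\begin{lemma}\label{lemm:patch}
Fix $R\geq 1$ and $\mu\geq 1$.
Suppose that for every large $n$ there is a random $[R]$-covering code of
length $n$, in which only $C(0)$ and $C(R)$ may be nonempty, such that
\[
 \E|C(R)|\leq(\mu+o(1))\frac{q^n}{V_q(n,R)}
 \quad\mbox{and}\quad
 \E|C(0)|=O\left(\frac{q^n}{(\ln n)^2}\right).
\]
Then $\mu^*_q(R)\leq\mu$.
\end{lemma}
\begin{proof}
Let $n=n_1+n_2$ with $n_2=\lfloor n/\ln\ln n\rfloor$.
Take the given code of length $n_1$, and an optimal code $D\subset G^{n_2}$
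of covering radius at most $R$.
Then $(C(R)\times G^{n_2})\cup(C(0)\times D)$ has covering radius at most
$R$.
By Lemma~\ref{lemm:greedy}, its expected density is at most
\[
 (\mu+o(1))\frac{V_q(n,R)}{V_q(n_1,R)}
 +O\left(\frac{1+\ln V_q(n_2,R)}{(\ln n)^2}\cdot
 \frac{V_q(n,R)}{V_q(n_2,R)}\right).
\]
The first term is $\mu+o(1)$, and the second is $O((\ln\ln n)^R/\ln n)$.
\qed
\end{proof}

Our codes will be color classes of colorings of $G^n$.
We need two measures of the quality of a coloring.

\begin{definition}
\rm
Let $\chi:G^n\to\Gamma$, where $\Gamma$ is a finite set of colors.
\begin{itemize}
\item
The \emph{defect} of $\chi$ is the fraction of pairs
$(x,\gamma)\in G^n\times\Gamma$ such that no word $y$ with $d(x,y)\leq 1$
has $\chi(y)=\gamma$.
\item
A pair $(x,\gamma)$ is \emph{bad} if, for some $g\in G\setminus\{0\}$, no
position $i$ has $\chi(x+ge_i)=\gamma$.
We call $\chi$ an \emph{$\eps$-selector} of length $n$ if at most an $\eps$
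fraction of the pairs are bad.
\end{itemize}
\end{definition}

Neither the defect nor the fraction of bad pairs increases when we append
coordinates that $\chi$ ignores.
We may also reduce the number of colors to any $m\geq 1$ without increasing
either given fraction: keep the $m$ colors that fail for the fewest words,
and merge the others into them.
Colors may be renamed freely, so we can identify $\Gamma$ with any group of
the same size.

\section{A construction for radius one}

This section proves Theorem~\ref{theo:main}.
The goal is a selector with almost as many colors as coordinates.
We begin with a single prime component of the alphabet.

\begin{lemma}\label{lemm:device}
Fix a prime $p$.
For every sufficiently large integer $M$, there is a map
$\phi:\Z_p^M\to\Z_M$ such that the increments
$D_{x,\lambda}(v)=\phi(x+\lambda e_v)-\phi(x)$ satisfy the following for
every $\lambda\in\Z_p\setminus\{0\}$.
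\begin{enumerate}
\item[(a)]
For each $x$, as $v$ varies, $D_{x,\lambda}(v)$ takes at least
$(1-M^{-1/10})M$ values.
\item[(b)]
For each $v$, as $x$ varies, $D_{x,\lambda}(v)$ takes at most $U$ values,
where $U=\exp(O(\sqrt{\ln M}))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b$ be the largest integer with $p^{b^2-1}\leq M^{3/4}$.
Put $N=p^{b^2-1}$ and $B=p^b$.
Then $b=\Theta(\sqrt{\ln M})$ and $N=M^{3/4-o(1)}$.

We first define a map $\phi_0:\Z_p^N\to\{0,\dots,N-1\}$.
Index the $N$ coordinates by the pairs
$(w,\xi)\in\Z_B^{b-1}\times\Z_p^{b-1}$.
For each $w$, read the vector $\sum_\xi x_{w,\xi}(1,\xi)\in\Z_p^b$ as the
base-$p$ digits of an element $u_w\in\Z_B$, least significant digit first.
In the same way, read
\[
 \sum_w u_w\cdot(1,w)\in\Z_B^b
\]
as the base-$B$ digits of an integer $X\in[0,B^b)$.
Set $\phi_0(x)=\lfloor X/p\rfloor$.

Add $\lambda\neq 0$ at position $(w,\xi)$, and let $t\in\Z_B$ be the
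resulting increment of $u_w$.
For fixed $w$, as $\xi$ varies, $t$ runs once through the elements that are
congruent to $\lambda$ modulo $p$.
These are units of $\Z_B$.
Hence, as $(w,\xi)$ varies, $t\cdot(1,w)$ runs once through the vectors
whose first entry is congruent to $\lambda$ modulo $p$.
So the new value of $X$ runs through a full residue class modulo $p$ in
$[0,B^b)$, and the new value of $\phi_0$ runs through all of
$\{0,\dots,N-1\}$.

Now fix $(w,\xi)$ and $\lambda$, and let $x$ vary.
There are at most $B$ values of $t$.
Given $t$, the increment of each base-$B$ digit of $X$ is known modulo $B$,
which leaves two possible integers.
Given the increment of $X$, there are at most two possible increments of
$\lfloor X/p\rfloor$.
Thus $\phi_0$ has at most $U_0=2^{b+1}B$ possible integer increments.

Next we pass from $N$ to $M$.
By Lemma~\ref{lemm:primes}, choose a prime $P\leq M/N$ with
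$P\geq(1-(M/N)^{-0.475})M/N$, and let $c=\lfloor N/P\rfloor$.
Take $P$ disjoint blocks of $N$ coordinates, indexed by $w\in\Z_P$, and
ignore the other coordinates.
Let $Y_w$ be the value of $\phi_0$ on block $w$.
Define the least nonnegative residues
\[
 A=\sum_w Y_w\bmod P,\qquad
 A'=\sum_w wY_w\bmod P,\qquad
 A''=\sum_w\lfloor Y_w/P\rfloor\bmod c,
\]
and let $\phi=A+PA'+P^2A''$.
This is an integer in $[0,M)$, which we regard as an element of $\Z_M$.

Every increment $(t,t',t'')\in\Z_P\times\Z_P\times\Z_c$ of $(A,A',A'')$
with $t\neq 0$ is attained.
Indeed, take the block $w=t'/t$.
By adding $\lambda$ at a suitable position of this block, we can give $Y_w$
any value in $[0,Pc)$.
So we can prescribe both $Y_w\bmod P$ and $\lfloor Y_w/P\rfloor\bmod c$.
The number of values attained is therefore at least
\[
 (P-1)Pc\geq\left(1-\frac1P\right)\left(1-\frac PN\right)PN
 \geq(1-M^{-1/10})M.
\]
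Here we used $P=M^{1/4+o(1)}$ and $PN\geq(1-M^{-0.118})M$.
This proves (a).

For (b), the integer increment of $Y_w$ determines $t$ and $t'$, and leaves
at most two choices for $t''$.
Each of $t,t',t''$ corresponds to at most two integer increments.
So $U=16U_0$ suffices.
\qed
\end{proof}

Property (a) says that the increments nearly form a permutation.
Property (b) lets us guess this permutation in advance with noticeable
success.
We record this in the form in which it is used.

\begin{lemma}\label{lemm:adder}
Fix a prime $p$ and $\lambda_0\in\Z_p\setminus\{0\}$.
For every sufficiently large prime $M$, there are $\eta=M^{-o(1)}$ and a
random map $\varphi:\Z_p^{\Z_M}\to\Z_M$ with the following property.
For each fixed $x$ and $\lambda\neq 0$ there is a permutation $f$ of
$\Z_M$, depending on the random choices defining $\varphi$, such that:
\begin{enumerate}
\item[(i)]
$f(v)=\varphi(x+\lambda e_v)-\varphi(x)$ for all but at most $M^{9/10}$
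values of $v$.
\item[(ii)]
If $\lambda=\lambda_0$, then for all $v,v'\in\Z_M$,
\[
 \Pr\{f(v)-f(v')=v-v'\}\geq\eta.
\]
\item[(iii)]
If $\lambda=\lambda_0$, then for all $z,z'\in\Z_M$ and an independent
random $y\in\Z_M$,
\[
 \Pr\{f^{-1}(y+z)-f^{-1}(y+z')=z-z'\}\geq\eta.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\phi$ from Lemma~\ref{lemm:device}.
By (a), for each $x$ and $\lambda$ we can fix a bijection
$\bar D_{x,\lambda}$ from the coordinates to $\Z_M$ that differs from
$D_{x,\lambda}$ at no more than $M^{9/10}$ coordinates.
Let $x$ and $x'$ be random.
By (b) and the Cauchy--Schwarz inequality,
$D_{x,\lambda_0}(v)=D_{x',\lambda_0}(v)$ with probability at least $1/U$,
for each $v$.
So $\bar D_{x,\lambda_0}$ and $\bar D_{x',\lambda_0}$ agree on average at
no fewer than $M/U-2M^{9/10}\geq M/(2U)$ coordinates.
Fix an $x'$ for which this bound holds on average over $x$.
Name the coordinates by the elements of $\Z_M$ so that
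$\bar D_{x',\lambda_0}$ is the identity.

Now $\bar D_{x,\lambda_0}$ is a permutation of $\Z_M$, and its number $s$
of fixed points has $\E s\geq M/(2U)$.
By convexity, for a random $x$ and a random ordered pair of distinct
elements of $\Z_M$,
\begin{equation}\label{eq:pair}
 \Pr\{\mbox{both are fixed by }\bar D_{x,\lambda_0}\}
 =\frac{\E[s(s-1)]}{M(M-1)}\geq\frac{1}{8U^2}.
\end{equation}
Let $\eta=1/(8U^2)$.

Choose $x^*\in\Z_p^{\Z_M}$, $\alpha\in\Z_M\setminus\{0\}$ and
$\beta\in\Z_M$ at random.
For a word $x$, define $\tilde x$ by
$\tilde x_w=x^*_w+x_{\alpha w+\beta}$, and put
\[
 \varphi(x)=\alpha\,\phi(\tilde x),\qquad
 f(v)=\alpha\,\bar D_{\tilde x,\lambda}\big((v-\beta)/\alpha\big).
\]
Then (i) holds.
For fixed $x$, the word $\tilde x$ is uniform and independent of
$(\alpha,\beta)$.

Items (ii) and (iii) are trivial when $v=v'$ and $z=z'$, respectively.
Otherwise, since $M$ is prime, each of
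\[
 \big((v-\beta)/\alpha,\ (v'-\beta)/\alpha\big)
 \quad\mbox{and}\quad
 \big((y+z)/\alpha,\ (y+z')/\alpha\big)
\]
is a uniform pair of distinct elements.
If $\bar D_{\tilde x,\lambda_0}$ fixes the first pair, then $f(v)=v-\beta$
and $f(v')=v'-\beta$.
If it fixes the second, then $f^{-1}(y+z)=y+z+\beta$, and likewise for
$z'$.
So both items follow from (\ref{eq:pair}).
\qed
\end{proof}

We call $\varphi$ an \emph{adder tuned to $\lambda_0$}.
The next lemma, which is the heart of the paper, combines adders for the
different components of $G$.

\begin{lemma}\label{lemm:main}
Let $M$ be a sufficiently large prime, and let $L$ be an integer with
$M^{1/200}\leq L\leq M^{1/100}$.
Then there is an $M^{-1/20}$-selector of length $M^L$ with $M^L$ colors.
\end{lemma}
\begin{proof}
Index the coordinates by the set $I$ of sequences $i=(i_1,\dots,i_L)$ over
$\Z_M$, with subscripts read modulo $L$.
The set of colors is $\Z_M^L$.

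\medskip\noindent
\emph{The coloring.}
Cut $1,\dots,L$ into consecutive runs of length $k$, the last of which may
be shorter.
Assign the $q-1$ nonzero elements of $G$ to the runs in rotation, and let
$g^\ell$ be the element assigned to the run containing $\ell$.
Each nonzero element gets at least $T=\lfloor L/(k(q-1))\rfloor$ full runs.

For $1\leq\ell\leq L$ and $1\leq j\leq k$, define
$\pi_{\ell,j}:I\to\Z_M$ by
\[
 \pi_{\ell,j}(i)=i_{\ell+j}-i_{\ell+j'},
\]
where $j'$ is the largest index such that $1\leq j'<j$ and
$g^\ell_{j'}\neq 0$.
If there is no such index, let $\pi_{\ell,j}(i)=i_{\ell+j}$.
Thus $\pi_{\ell,j}$ depends only on $i_{\ell+1},\dots,i_{\ell+j}$, and it
is a bijection as a function of the last of these.

For $x\in G^I$, let $x^{\ell,j}\in\Z_{p_j}^{\Z_M}$ be the word whose entry
at $v$ is the sum of the $j$-th components of $x_i$ over all $i$ with
$\pi_{\ell,j}(i)=v$.
Take independent adders $\varphi_{\ell,j}$ for the primes $p_j$, tuned to
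$g^\ell_j$, or to $1$ if $g^\ell_j=0$.
Let $\eta=M^{-o(1)}$ be a value that works for all of them.
Define $\chi:G^I\to\Z_M^L$ by
\[
 \chi(x)_\ell=\sum_{j=1}^k\varphi_{\ell,j}(x^{\ell,j}).
\]

\medskip\noindent
\emph{Passing to permutations.}
Fix $x$ and $g\neq 0$.
Let $J=\{j:g_j\neq 0\}$ and $h=\max J$.
Adding $g$ to $x$ at position $i$ adds $g_j$ to $x^{\ell,j}$ at position
$\pi_{\ell,j}(i)$.
For $j\in J$, let $f_{\ell,j}$ be the permutation that
Lemma~\ref{lemm:adder} provides for $\varphi_{\ell,j}$, the word
$x^{\ell,j}$ and $\lambda=g_j$.
Define $F:I\to\Z_M^L$ by
\[
 F(i)_\ell=\sum_{j\in J}f_{\ell,j}(\pi_{\ell,j}(i)).
\]
All fibers of $\pi_{\ell,j}$ have the same size.
So, by Lemma~\ref{lemm:adder}(i),
\begin{equation}\label{eq:ideal}
 F(i)=\chi(x+ge_i)-\chi(x)
 \quad\mbox{for all but $kLM^{-1/10}|I|$ positions $i$.}
\end{equation}
We claim that, over the choice of the adders and a random $y\in\Z_M^L$,
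\begin{equation}\label{eq:onto}
 \Pr\{y\notin F(I)\}\leq 1/M.
\end{equation}

\medskip\noindent
\emph{Solutions as fixed points.}
The $\ell$-th equation of the system $F(i)=y$ is
\begin{equation}\label{eq:step}
 f_{\ell,h}(\pi_{\ell,h}(i))
 =y_\ell-\sum_{j\in J\setminus\{h\}}f_{\ell,j}(\pi_{\ell,j}(i)).
\end{equation}
For any values of $i_{\ell+1},\dots,i_{\ell+h-1}$, exactly one value of
$i_{\ell+h}$ satisfies it.
This defines a map
\[
 \tau_\ell:\Z_M^{h-1}\to\Z_M^{h-1},\qquad
 (i_{\ell+1},\dots,i_{\ell+h-1})\mapsto(i_{\ell+2},\dots,i_{\ell+h}).
\]
Let $\tau=\tau_L\circ\cdots\circ\tau_1$.
Starting from a fixed point $(i_2,\dots,i_h)$ of $\tau$, the equations
generate digits $i_2,\dots,i_{L+h}$ with $i_{L+r}=i_r$ for
$2\leq r\leq h$.
These digits form an element $i\in I$ with $F(i)=y$.
A constant map has a fixed point, so it is enough to show that $\tau$ is
constant with probability at least $1-1/M$.
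(For $h=1$ its domain is a single point.)

\medskip\noindent
\emph{Coalescence.}
Step $\ell$ depends only on $y_\ell$ and on
$\varphi_{\ell,1},\dots,\varphi_{\ell,k}$.
Hence the steps are independent.
Consider a step with $g^\ell=g$, and two inputs $w,w'\in\Z_M^{h-1}$.
We show that they produce the same new digit $i_{\ell+h}$ with probability
at least $\eta^k$.

If $J=\{h\}$, then (\ref{eq:step}) does not involve the input, and there is
nothing to prove.
Otherwise, let $h'$ be the second largest element of $J$, and put
$\Delta=w_{h'}-w'_{h'}$.
Since $g^\ell=g$, the definition of the maps $\pi_{\ell,j}$ gives
\begin{equation}\label{eq:telescope}
 \sum_{j\in J\setminus\{h\}}\pi_{\ell,j}(i)=i_{\ell+h'}
 \quad\mbox{and}\quad
 i_{\ell+h}=\pi_{\ell,h}(i)+i_{\ell+h'}.
\end{equation}
By Lemma~\ref{lemm:adder}(ii), with probability at least $\eta^{k-1}$, each
$f_{\ell,j}$ with $j\in J\setminus\{h\}$ preserves the difference between
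its two arguments.
In this case, by the first identity in (\ref{eq:telescope}), the right-hand
sides of (\ref{eq:step}) for $w$ and $w'$ are $y_\ell+z$ and $y_\ell+z'$
with $z-z'=-\Delta$.
The values $z$ and $z'$ are independent of $y_\ell$ and
$\varphi_{\ell,h}$.
By Lemma~\ref{lemm:adder}(iii), with conditional probability at least
$\eta$, the two resulting values of $\pi_{\ell,h}(i)$ also differ by
$-\Delta$.
By the second identity in (\ref{eq:telescope}), the two new digits then
differ by $-\Delta+\Delta=0$.

Now follow the images of two starting points under
$\tau_1,\tau_2,\dots$.
In each full run assigned to $g$, whatever happened earlier, all $k$ new
digits agree with probability at least $\eta^{k^2}$.
Since $h-1\leq k$, the two images then coincide, and they stay together
afterwards.
Comparing every starting point with a fixed one, we get
\[
 \Pr\{\tau\mbox{ is not constant}\}
 \leq M^k\big(1-\eta^{k^2}\big)^T
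 \leq M^k\exp\big(-M^{1/200-o(1)}\big)\leq 1/M.
\]
This proves (\ref{eq:onto}).

\medskip\noindent
\emph{Counting bad pairs.}
By (\ref{eq:ideal}) and (\ref{eq:onto}), for fixed $x$ and $g$, the
expected fraction of colors that are not of the form $\chi(x+ge_i)$ is at
most $1/M+kLM^{-1/10}$.
Sum over $g$ and average over $x$.
Some choice of the adders then has a fraction of bad pairs at most
$(q-1)(1/M+kM^{-9/100})\leq M^{-1/20}$.
\qed
\end{proof}

The freedom in the choice of $M$ and $L$ gives selectors of all sizes.

\begin{corollary}\label{coro:selector}
For every sufficiently large $m$, there is a $(\ln m)^{-4}$-selector with
$m$ colors and length at most $(1+(\ln m)^{-4})m$.
\end{corollary}
\begin{proof}
Let $L=\lfloor\ln m/(100\ln\ln m)\rfloor$, and let $M$ be the least prime
with $M\geq m^{1/L}$.
Then $M=(1+o(1))(\ln m)^{100}$, and $M^{1/200}\leq L\leq M^{1/100}$.
By Lemma~\ref{lemm:primes}, $M\leq(1+M^{-0.4})m^{1/L}$, so that
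$m\leq M^L\leq(1+(\ln m)^{-4})m$.
Apply Lemma~\ref{lemm:main}, and reduce the number of colors to $m$.
\qed
\end{proof}

A selector reaches its colors with any one prescribed value $g$.
To profit from all $q-1$ values, we sort the syndromes by their first
nonzero entry, as in a Hamming code.

\begin{corollary}\label{coro:coloring}
There is a function $m(n)=(1-o(1))(q-1)n$ such that, for every large $n$
and every $1\leq m\leq m(n)$, the space $G^n$ has a coloring with $m$
colors and defect $O((\ln n)^{-4})$.
\end{corollary}
\begin{proof}
Put
\[
 \eps=16(\ln n)^{-4},\qquad
 t=\lceil 4\log_q\ln n\rceil,\qquad
 m_0=\left\lfloor\frac{(q-1)n}{(1+\eps)q^t}\right\rfloor,
\]
and let $m(n)=q^tm_0$.
It suffices to treat $m=m(n)$.
Note that $m_0\geq\sqrt n$.
For $1\leq r\leq t$, Corollary~\ref{coro:selector} gives an $\eps$-selector
$\chi_r$ with colors $\Gamma_r=G^{t-r}\times\Z_{m_0}$ and length at most
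$(1+\eps)q^{t-r}m_0$.
These lengths sum to at most $n$.
So we can give $\chi_1,\dots,\chi_t$ disjoint blocks $x_1,\dots,x_t$ of a
word $x\in G^n$.
Let $s(x_r)\in G$ be the sum of the entries of $x_r$, and define
\[
 H(x)=\sum_{r=1}^t\big(0^{r-1},\,s(x_r),\,\chi_r(x_r)\big)
 \in G^t\times\Z_{m_0}.
\]

For a random word $x$ and a random color $\gamma$, the difference
$\gamma-H(x)$ is uniform and independent of $x$.
With probability $1-q^{-t}$, it has the form $(0^{r-1},g,\delta)$ with
$r\leq t$, $g\neq 0$ and $\delta\in\Gamma_r$.
Given $r$ and $g$, the pair $(x_r,\chi_r(x_r)+\delta)$ is uniform, so it is
bad for $\chi_r$ with probability at most $\eps$.
If it is not bad, then adding $g$ at a suitable position of $x_r$ increases
$s(x_r)$ by $g$ and $\chi_r(x_r)$ by $\delta$.
The resulting word has color $\gamma$.
Hence the defect of $H$ is at most $q^{-t}+\eps$.
\qed
\end{proof}

We can now prove Theorem~\ref{theo:main}.
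Take the coloring of Corollary~\ref{coro:coloring} with $m(n)$ colors.
Let $C(1)$ be the class of a random color, and let $C(0)$ be the set of
words that are not within distance one of $C(1)$.
This is a $[1]$-covering code with
\[
 \E|C(1)|=\frac{q^n}{m(n)}=(1+o(1))\frac{q^n}{V_q(n,1)}
 \quad\mbox{and}\quad
 \E|C(0)|=O\left(\frac{q^n}{(\ln n)^4}\right).
\]
Lemma~\ref{lemm:patch} gives $\mu^*_q(1)\leq 1$.
Since $\mu_q(n,1)\geq 1$ for all $n$, the theorem follows.

\section{An extension to larger radii}

In this section we prove Theorems~\ref{theo:transfer}
and~\ref{theo:loglog}.
Corollary~\ref{coro:coloring} lets a long block over $G$ play the role of
one symbol of any other alphabet.
Consequently, a single finite code over any alphabet bounds $\mu^*_q(R)$
for all $q$.

\begin{lemma}\label{lemm:lift}
For all integers $q,a\geq 2$ and $N>R\geq 1$,
\[
 \mu^*_q(R)\leq
 \left(\frac{a}{a-1}\cdot\frac{N+R}{N-R}\right)^R\mu_a(N,R).
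\]
\end{lemma}
\begin{proof}
Fix an optimal code $C_0\subset\Z_a^N$ of covering radius at most $R$.
Let $n$ be large, let $n_0=\lfloor n/(N+R)\rfloor$, and let $P$ be the
largest prime with $aP\leq m(n_0)$.
Then
\[
 P=(1-o(1))\frac{(q-1)n}{a(N+R)}.
\]
By Corollary~\ref{coro:coloring}, there is a coloring
$(s,\chi):G^{n_0}\to\Z_a\times\Z_P$ of defect $\eps=O((\ln n)^{-4})$.
Take disjoint blocks $y_1,\dots,y_{N+R}$ of length $n_0$ in a word
$y\in G^n$.
Let $c_i=(1,i,\dots,i^{R-1})\in\Z_P^R$.
Since $P>N+R$, any $R$ of the vectors $c_1,\dots,c_{N+R}$ form a basis.
Choose $u\in\Z_a^N$ and $z\in\Z_P^R$ at random, and define
\[
 \sigma(y)=u+(s(y_1),\dots,s(y_N)),\qquad
 \theta(y)=z-\sum_{i=1}^{N+R}\chi(y_i)c_i.
\]
Let $C(R)=\{y:\sigma(y)\in C_0,\ \theta(y)=0\}$, and let $C(0)$ be the set
of words that are not within distance $R$ of $C(R)$.
We have $\E|C(R)|=q^n|C_0|/(a^NP^R)$.

To bound $\E|C(0)|$, let $y$ be random.
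Then $y$, $\sigma(y)$ and $\theta(y)$ are independent and uniform.
By a fixed rule, choose a word of $C_0$ within distance $R$ of $\sigma(y)$,
and write it as $\sigma(y)+(\alpha_1,\dots,\alpha_N)$.
Put $\alpha_i=0$ for $i>N$.
Extend $\{i:\alpha_i\neq 0\}$ to a set $S$ of exactly $R$ blocks, again by
a fixed rule.
Solve $\sum_{i\in S}\nu_ic_i=\theta(y)$.
Suppose that, for each $i\in S$, some word within distance one of $y_i$ has
the color
\[
 (s(y_i)+\alpha_i,\ \chi(y_i)+\nu_i).
\]
Replacing the blocks in $S$ by these words yields a word of $C(R)$ within
distance $R$ of $y$.

Given $\sigma(y)$, the set $S$ and the $\alpha_i$ are fixed, and each
$\nu_i$ is uniform and independent of $y$.
So the pair formed by $y_i$ and its required color is uniform on a $1/a$
fraction of all pairs.
It therefore fails with probability at most $a\eps$.
Hence $\E|C(0)|\leq Ra\eps\,q^n$.

Since $V_q(n,R)=(1+o(1))((q-1)n)^R/R!$, Lemma~\ref{lemm:patch} gives
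\[
 \mu^*_q(R)\leq\frac{|C_0|}{a^N}\cdot\frac{(a(N+R))^R}{R!}.
\]
It remains to note that $V_a(N,R)\geq((a-1)(N-R))^R/R!$.
\qed
\end{proof}

Letting $N\to\infty$ proves Theorem~\ref{theo:transfer}.

For Theorem~\ref{theo:loglog} we need one good finite code.
We split a word into a \emph{head} and a \emph{tail}.
For each syndrome of the tail, the head receives an $[R]$-covering code
that uses all radii from $R-L$ to $R$.
The tail has few syndromes, so we can afford a union bound over them.

\begin{lemma}\label{lemm:headtail}
Let $a$ be a prime power, $N=N_1+N_2$ with $N_2\leq a$, and $1\leq L<R$.
Let $W$ be the number of words of $\F_a^N$ that have weight at most $R$,
and weight at most $L$ on the last $N_2$ coordinates.
Then, for every $0\leq\rho\leq 1$,
\[
 \frac{K_a(N,R)}{a^N}\leq
 \rho+a^{2L}e^{-\rho W}\,\frac{K_a(N_2,R)}{a^{N_2}}.
\]
\end{lemma}
\begin{proof}
Let $\psi:\F_a^{N_2}\to\F_a^{2L}$ be the linear map of a Vandermonde matrix
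with distinct nodes.
It is injective on the words of weight at most $L$.
For each $s\in\F_a^{2L}$, form a set $A_s\subset\F_a^{N_1}$ by including
every word independently with probability $\rho$.
For $0\leq r\leq L$, let $C_s(R-r)$ be the union of the sets
$A_{s+\psi(v)}$ over all $v\in\F_a^{N_2}$ of weight $r$.

Fix a head $x_1$ and a syndrome $s$.
As $(v_1,v_2)$ runs through the $W$ words in the statement, the pairs
$(x_1+v_1,\,s+\psi(v_2))$ are distinct.
So, with probability at least $1-(1-\rho)^W$, there is an $r\leq L$ such
that $x_1$ is within distance $R-r$ of $C_s(R-r)$.
Let $C(0)$ be the set of heads for which this fails for some $s$.
Then $\E|C(0)|\leq a^{N_1}a^{2L}e^{-\rho W}$.
For every $s$, the codes $C(0),C_s(R-L),\dots,C_s(R)$ form an
$[R]$-covering code.

Let $D\subset\F_a^{N_2}$ be an optimal code of covering radius at most $R$,
and put
\[
 C=\{(y_1,y_2):y_1\in A_{\psi(y_2)}\}\ \cup\ (C(0)\times D).
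\]
Consider a word $(x_1,x_2)$.
If $x_1\in C(0)$, it is covered by the second part of $C$.
Otherwise there are $v$ of some weight $r\leq L$ and
$y_1\in A_{\psi(x_2+v)}$ with $d(x_1,y_1)\leq R-r$.
Then $(y_1,x_2+v)\in C$ is within distance $R$ of $(x_1,x_2)$.
Finally, $\E|C|/a^N$ is at most the stated bound.
\qed
\end{proof}

We now prove Theorem~\ref{theo:loglog}.
In the rest of this section $R\to\infty$, and implied constants are
absolute.
Let $a$ be the power of two in $[R^3,2R^3)$, and set
\[
 N=R^3,\qquad
 N_2=\left\lfloor\frac{N}{8\ln R}\right\rfloor,\qquad
 L=\left\lfloor\frac{R}{\ln R}\right\rfloor,\qquad
 \kappa=R\ln\ln R+11R.
\]
Then $a^{2L}\leq R^{8L}\leq e^{8R}$.
A random word of weight at most $R$ has more than $L$ nonzero entries in
the tail with probability at most
\[
 \binom{R}{L+1}\left(\frac{N_2}{N}\right)^{L+1}
 \leq\left(\frac{e}{8}\right)^{L+1}\leq e^{-R/\ln R}.
\]
Hence $W\geq(1-e^{-R/\ln R})V_a(N,R)$.
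Moreover,
\[
 \frac{V_a(N,R)}{V_a(N_2,R)}\leq\left(\frac{N}{N_2-R}\right)^R
 \leq(9\ln R)^R,
\]
and $\mu_a(N_2,R)\leq 1+7R\ln R$ by Lemma~\ref{lemm:greedy}.
Apply Lemma~\ref{lemm:headtail} with $\rho=\kappa/W\leq 1$, and multiply by
$V_a(N,R)$:
\begin{eqnarray*}
 \mu_a(N,R)
 &\leq&\frac{\kappa}{1-e^{-R/\ln R}}
 +e^{8R-\kappa}(9\ln R)^R(1+7R\ln R)\\
 &=&\kappa+o(1)+(9e^{-3})^R(1+7R\ln R)\ =\ \kappa+o(1).
\end{eqnarray*}
For these values of $a$ and $N$, the factor in Lemma~\ref{lemm:lift} is
$1+O(1/R)$.
Thus $\mu^*_q(R)\leq\kappa+O(\ln\ln R)\leq R\ln\ln R+12R$ for every $q$,
once $R$ exceeds an absolute constant.

\section{Conclusion}

The sphere-covering bound for radius one is asymptotically tight over every
alphabet.
For larger radii, Theorem~\ref{theo:transfer} shows that alphabets without
a field structure add no difficulty, since it is enough to prove the
conjecture for large primes.
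Our method does not give the packing counterpart of
Theorem~\ref{theo:main}, which~\cite{KP88} established for prime powers.
The balls in our codes overlap very little, but they are not disjoint.
It would be interesting to know whether single-error-correcting codes over
six symbols can approach the Hamming bound.

\end{document}
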